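# Local Privacy Squares the Sample Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare estimation under local differential privacy with classical estimation, over arbitrary statistical models and with arbitrary interaction among the users. Suppose that an $\alpha$-locally private protocol with $n$ users, $\alpha\le1$, estimates a distribution or minimizes a bounded risk to accuracy $\varepsilon$. We show that $O(\alpha\sqrt n/\varepsilon+1/\varepsilon^2)$ raw observations then give accuracy $O(\varepsilon)$. Hence a classical minimax rate $n^{-\gamma}$ with $\gamma<1/2$ always degrades at least to $(n\alpha^2)^{-\gamma/(2-2\gamma)}$, and this is attained on smoothness classes. The proof rests on a data processing inequality that extends Fano's method to every packing and every interactive protocol. We also prove a simulation theorem, which covers tests and functionals. A centrally private curator with $\widetilde O(\alpha\sqrt n/\varepsilon)$ observations can reproduce the entire transcript of any such protocol, as if it had been run on an $\varepsilon$-contamination of the population. This sample size is optimal up to logarithmic factors.

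## 1 Introduction

In the local model of privacy, individuals randomize their own data before anyone else sees it. The basic statistical question is how many more individuals this requires.

Duchi, Jordan and Wainwright [10] posed the question in minimax terms and answered it for several canonical problems. Their answers follow a pattern. For means and multinomials in dimension $d$, privacy at level $\alpha$ replaces the sample size $n$ by $n\alpha^2/d$. Learning a distribution on $d$ points to total variation error $\varepsilon$ therefore takes $d^2/(\alpha^2\varepsilon^2)$ users instead of $d/\varepsilon^2$. For densities of smoothness $\beta$, the error $n^{-\beta/(2\beta+1)}$ becomes $(n\alpha^2)^{-\beta/(2\beta+2)}$. In both distribution estimation problems, the private sample complexity $n_\alpha$ and the classical one $n_0$ satisfy
$$\alpha^2 n_\alpha\asymp \varepsilon^2 n_0^2. \tag{1}$$

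Later work has found the same pattern in many models, each time from special structure: independent coordinates, a hypercube of orthogonal perturbations, or a smooth parametrization. The general Fano inequality of [10] that captures the dimension is restricted to non-interactive protocols, and its authors asked for an interactive counterpart.

We show that the lower bound in (1) needs no structure in the model and no restriction on interaction. It follows from a reduction that turns a private protocol into an ordinary estimator using about the square root as many observations.

### 1.1 Our contributions

For a protocol with $n$ users and privacy level $\alpha$, write
$$N=n\sinh^2(\alpha/2).$$
Thus $N\asymp n\alpha^2$ for $\alpha\le1$, and $N\asymp ne^\alpha$ for $\alpha\ge1$.

Theorem 1 is a data processing inequality. For any prior on a parameter $V$, the transcript $Z$ of any protocol satisfies
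$$I(V;Z)\le I(V;X_1,\dots,X_m)+\frac Nm\qquad\text{for every } m\ge1 .$$
Any Fano argument with $e^d$ hypotheses therefore applies to private protocols with effective sample size $O(N/d)$.

Theorem 2 is the squaring law. It covers distribution estimation, regression with bounded responses and the minimization of any bounded risk, over every model. It states that
$$n_0(C\varepsilon)\lesssim \frac{\sqrt N}{\varepsilon}+\frac1{\varepsilon^2}$$
whenever some protocol achieves accuracy $\varepsilon$. Every classical lower bound for these problems thus yields a private one, however it was proved. There are no logarithmic losses.

Theorem 3 makes no reference to a loss function. Run the protocol on $n$ virtual users drawn from a randomly weighted sample of size $\widetilde O(\alpha\sqrt n/\varepsilon)$. The resulting transcript is nearly distributed as on an $\varepsilon$-contaminated population, and it is differentially private with respect to the small sample. In particular, a curator with $\widetilde O(\sqrt n)$ records can imitate $n$ local users at the same level $\alpha$, up to $\alpha$-contamination. Up to logarithms, the squaring law then extends to every robust problem, including tolerant tests and all functionals that are Lipschitz in total variation.

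These results bound the cost of privacy from below. The square is attained in a broad family of models (Proposition 1), while for some problems, such as learning parities, the cost is much larger [19]. We compare with earlier work in Section 6 and give the proofs in Sections 7–9.

**Notation.** We write $Pf=\int f\,dP$ and $\|P-P'\|_{\rm TV}=\sup_A|P(A)-P'(A)|$. The Kullback–Leibler divergence is $D(\cdot\|\cdot)$, and $\mathrm{kl}(p\|q)$ is its value for Bernoulli laws. The point mass at $x$ is $\mathbf e_x$, and $|B|$ is the total mass of a measure $B$. The symbols $C$, $\lesssim$ and $\asymp$ involve universal constants unless stated otherwise, and $\widetilde O$ hides logarithmic factors.

## 2 Background and problem formulation

**Protocols.** Each of $n$ users holds an observation $X_i\in\mathcal X$. In a *fully interactive* protocol [11, 17], users write messages on a public board, in an order determined by the board and by public coins. A user may speak many times. Each message depends on the board, on the sender's observation and on the sender's private coins. The transcript $Z$ includes the public coins. We require only that changing one observation changes the probability of any set of transcripts by a factor of at most $e^\alpha$.

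All we use about such a protocol is the following description.

**Definition 1.** An *$\alpha$-private protocol for $n$ users* is a Markov kernel of the form
$$Q(dz\mid x_1,\dots,x_n)=\prod_{i=1}^nf_i(z,x_i)\,\mu(dz),\qquad 1\le f_i\le e^\alpha,$$
where $\mu$ is a finite measure and the $f_i$ are jointly measurable.

This is the usual rectangle property of communication protocols. With discrete messages, the probability of a transcript $z$ is a data-free factor times $\prod_iq_i(z,x_i)$. Here $q_i(z,x_i)$ is the probability that user $i$ sends the messages attributed to her in $z$ when the others send theirs. Privacy says that $q_i(z,\cdot)$ varies by a factor of at most $e^\alpha$ for every transcript that can occur, and we divide it by its infimum. For general messages one uses densities and essential infima, modified on null sets. The non-interactive and sequentially interactive channels of [10] are special cases.

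When the observations are i.i.d. from $P$, the transcript has law
$$M_P(dz)=\prod_{i=1}^nPf_i(z,\cdot)\,\mu(dz). \tag{2}$$

An algorithm is *$(\alpha,\delta)$-private* if changing one input changes the probability $p$ of any output event to at most $e^\alpha p+\delta$. When the algorithm is run by a curator who sees all the data, we call it *centrally* private. In the local model the relaxation adds little.

**Lemma 1.** *Consider a fully interactive protocol with finitely many rounds and discrete messages whose transcript is $(\alpha,\delta)$-private. There is a $2\alpha$-private protocol whose transcript is within total variation $2n\delta$ of it on every input.*

The proof is in Appendix A. For $\alpha\le1$ and $\delta\ll1/n$, our sample complexity bounds therefore extend to such protocols, with different constants.

**Sample complexity.** A problem consists of a model $\mathcal P$, which is any set of distributions on $\mathcal X$, and a loss $\ell(P,\theta)$ for each answer $\theta$. A procedure has *accuracy $\varepsilon$* if, for every $P\in\mathcal P$, its answer has loss at most $\varepsilon$ with probability at least $2/3$.

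Let $n_0(\varepsilon)$ be the least number of raw observations with which accuracy $\varepsilon$ can be achieved. Let $n_\alpha(\varepsilon)$ be the least number of users with which it can be achieved from the transcript of an $\alpha$-private protocol. Any randomness in the final estimator is counted as part of the transcript. We set $N(\varepsilon)=n_\alpha(\varepsilon)\sinh^2(\alpha/2)$.

## 3 Mutual information under arbitrary interaction: Fano's method

### 3.1 A data processing inequality

Our first result says that a small raw sample predicts the transcript of a large private protocol.

**Theorem 1.** *Let $\alpha>0$, let $Q$ be an $\alpha$-private protocol for $n$ users, and let $m\ge1$. For every distribution $P$, the empirical measure $\widehat P_m$ of $m$ independent draws from $P$ satisfies*
$$\mathbb E\,D\big(M_P\,\|\,M_{\widehat P_m}\big)\le \frac Nm. \tag{3}$$
*Consequently, if $V$ is any random variable and the observations are i.i.d. from $P_V$ given $V$, then*
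$$I(V;Z)\le I(V;X_1,\dots,X_m)+\frac Nm. \tag{4}$$
*In particular, with $I_1=I(V;X_1)$,*
$$I(V;Z)\le 2\sqrt{NI_1}+I_1. \tag{5}$$

**Remarks.** The information bounds of [10] are linear in $n$, whereas (5) grows as $\sqrt n$. For $\alpha\le1$, a transcript can contain of order $n\alpha^2$ nats about the users' own data. On a finite sample space, (5) shows that it contains at most $2\sqrt{N\log|\mathcal X|}+\log|\mathcal X|$ nats about the population.

### 3.2 Consequences for minimax theory

Suppose $V$ is uniform on $e^d$ hypotheses. Taking $m=\lceil4N/d\rceil$ in (4) gives $I(V;Z)\le I(V;X_1,\dots,X_m)+d/4$. The additive term affects only the constants in Fano's inequality. This proves the reduction $n\mapsto n\alpha^2/d$ for every packing, with the logarithm of its size in the role of the dimension.

**Corollary 1 (Interactive form of Fano's method).** *Let $\{P_v\}$ be a family of $e^d$ distributions with $D(P_v\|P_0)\le\rho$ for some $P_0$, and suppose that $d\ge3(\rho+\log2)$. If an $\alpha$-private protocol identifies a uniformly chosen index with probability at least $2/3$, then*
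$$N\ge \frac{d^2}{36\rho}.$$

The classical Fano bound is $n\gtrsim d/\rho$. When a model has local $\varepsilon$-packings with log-cardinality $H(\varepsilon)$ and $\rho\asymp\varepsilon^2$, it leads to Le Cam's equation $n\varepsilon^2\asymp H(\varepsilon)$; see [24]. Corollary 1 gives the private lower bound
$$N\varepsilon^2\gtrsim H(\varepsilon)^2 .$$
The choices $H\asymp d$ and $H(\varepsilon)\asymp\varepsilon^{-1/\beta}$ give the multinomial and density rates of [10], under full interaction.

### 3.3 The conjectured linear bound

For non-interactive protocols, Corollary 4 of [10] states that
$$I(V;Z)\le n(e^\alpha-1)^2\sup_{\|\gamma\|_\infty\le1}\operatorname{Var}(P_V\gamma).$$
Its authors conjectured that this remains true under interaction. It does not, so a bound of a different form is needed. The following example is a simple case of the block-sparse phenomenon in [1].

Let $V=(u,y)$ be uniform on $\{1,\dots,k\}\times\{\pm1\}^k$. Let $X$ be a $k\times k$ sign matrix whose row $u$ equals $y$ and whose other entries are independent and uniform. Marginally $X$ is uniform, and $P_{u,y}\gamma$ is the conditional mean of $\gamma$ given that row $u$ equals $y$. The centered conditional means given different rows are orthogonal, so $\operatorname{Var}(P_V\gamma)\le1/k$.

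At $\alpha=1$, two rounds of randomized response with $n=O(k\log k)$ users recover $V$ with probability $2/3$. The first round estimates the means in the first column and finds $u$, and the second reads row $u$. Hence $I(V;Z)\gtrsim k$, while the conjectured bound is $O(\log k)$.

## 4 From private to classical estimators: the squaring law

Corollary 1 requires a packing. We now dispense with it and compare the two sample complexities directly.

### 4.1 A reduction for arbitrary models

The only property we need is that a good answer can be picked from a list using held-out data.

**Definition 2.** A loss can be *validated from $\varepsilon$ to $\varepsilon'$ at cost $v\ge1$* if the following holds for every $L\ge2$. There is a rule that receives answers $\theta_1,\dots,\theta_L$ and $\lceil v\log L\rceil$ independent draws from $P\in\mathcal P$. Whenever $\min_l\ell(P,\theta_l)\le\varepsilon$, it returns an answer of loss at most $\varepsilon'$ with probability at least $9/10$.

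The common losses of estimation and learning have this property over every model.

**Lemma 2.** *For $0<\varepsilon\le1$, each of the following losses can be validated from $\varepsilon$ to $C\varepsilon$ at cost $C/\varepsilon^2$:*

- *(a) the excess risk $Pc(\theta,\cdot)-\inf_{\theta'\in\Theta_0}Pc(\theta',\cdot)$, for any cost $c$ with values in $[0,1]$ and any comparison class $\Theta_0$;*
- *(b) the error $\sup_{f\in\mathcal F}|Pf-\theta(f)|$ of estimates $\theta(f)\in[0,1]$, for any class $\mathcal F$ of functions with values in $[0,1]$, which includes total variation;*
- *(c) the Hellinger distance;*
- *(d) the $L^2$ error, under the covariate distribution, in regression with responses in $[0,1]$.*

**Theorem 2 (Squaring law).** *Let $\mathcal P$ be any model and let $\alpha>0$. If the loss can be validated from $\varepsilon$ to $\varepsilon'$ at cost $v$, then*
$$n_0(\varepsilon')\le16\sqrt{v\,N(\varepsilon)}+14v .$$
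*In particular, there are universal constants $C,C'$ such that, for each loss in Lemma 2,*
$$n_\alpha(\varepsilon)\,\sinh^2(\alpha/2)\;\gtrsim\;\varepsilon^2\,n_0(C\varepsilon)^2\qquad\text{whenever } n_0(C\varepsilon)\ge C'/\varepsilon^2. \tag{6}$$

**Remarks.** The classical estimator is a bootstrap. It runs the private protocol many times on resamples of a small sample and validates the answers. It does not use the model, and it succeeds at every $P$ at which the protocol succeeds. The condition in (6) excludes only problems that are, up to a constant, no harder than estimating the bias of a coin.

For example, agnostic learning of a class of VC dimension $d$ has $n_0(\varepsilon)\asymp d/\varepsilon^2$. For large $d$ and small $\varepsilon$, every private learner therefore needs $N\gtrsim d^2/\varepsilon^2$. For nonparametric problems, substitution in (6) gives a rule for exponents.

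**Corollary 2.** *Take any model and any loss in Lemma 2. Suppose that $n_0(\varepsilon)\ge c\,\varepsilon^{-1/\gamma}$ for all small $\varepsilon$, where $c>0$ and $0<\gamma<1/2$. Then for some $c'>0$ and all small $\varepsilon$,*
$$N(\varepsilon)\ge c'\varepsilon^{-(2-2\gamma)/\gamma}.$$

Thus a classical rate $n^{-\gamma}$ forces a private rate no faster than $N^{-\gamma/(2-2\gamma)}$. The exponent strictly decreases for every $\gamma<1/2$. At $\gamma=\beta/(2\beta+1)$ it becomes $\beta/(2\beta+2)$, as in [10].

### 4.2 Attainability

For distributions on $d$ points in total variation, $n_0(\varepsilon)\asymp d/\varepsilon^2$. The mechanism of Ye and Barg [26] achieves $N(\varepsilon)\lesssim d^2/\varepsilon^2$ whenever $e^\alpha\lesssim d$. So (6) has the right dependence on all three of $n_0$, $\varepsilon$ and $\alpha$.

More generally, the square is exact whenever a stable linear approximation, such as a histogram or a wavelet projection, gives the classical rate. Here $\|\cdot\|_1$ is the total mass of the absolute value of a signed measure.

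**Proposition 1.** *Let $\alpha\le1$ and use the total variation loss. Suppose that for each $d$ there are a space $E_d$ of signed measures, of dimension at most $d$, and a measurable map $t_d:\mathcal X\to E_d$ such that*
$$\sup_x\|t_d(x)\|_1\le A,\qquad \sup_{P\in\mathcal P}\|\mathbb E_Pt_d(X)-P\|_1\le Ad^{-s}.$$
*Suppose also that $n_0(\varepsilon)\ge c\,\varepsilon^{-2-1/s}$ for all small $\varepsilon$. Then for all small $\varepsilon$, with constants depending on $A$, $c$ and $s>0$,*
$$\alpha^2n_\alpha(\varepsilon)\asymp\varepsilon^2n_0(\varepsilon)^2\asymp\varepsilon^{-2-2/s}.$$
*A non-interactive protocol attains this order.*

## 5 From local to central privacy: simulation by a weighted bootstrap

For a test or a scalar functional, validating an answer may be as hard as finding one, and Theorem 2 then says nothing. We need to produce a single transcript with the correct law.

This cannot be done cheaply for $P$ itself. For $\alpha\le1$, a protocol can estimate the bias of a coin to within $O(N^{-1/2})$, which takes of order $N$ raw observations. The obstacle disappears once $P$ may be slightly contaminated. An *$\varepsilon$-contamination* of $P$ is a distribution $(1-\tau)P+\tau G$ with $0\le\tau\le\varepsilon$ and $G$ arbitrary.

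### 5.1 The simulation theorem

**Theorem 3.** *Let $\alpha>0$ and $\varepsilon,\delta\in(0,1/2]$, and put $\Gamma=4+2(e^\alpha-1)\sqrt n$. There is an integer*
$$m\le C\,\frac{\Gamma}{\varepsilon}\,\log^3\frac{\Gamma}{\varepsilon\delta}$$
*and a randomized map from samples $(x_1,\dots,x_m)$ to distributions $\widetilde P$ with the following property. For any $\alpha$-private protocol $Q$ for $n$ users, consider the algorithm that forms $\widetilde P$, draws $n$ independent points from it, runs $Q$ on them and releases the transcript.*

- *(a) The algorithm is $(\varepsilon,\delta)$-centrally private.*
- *(b) For every $P$ there is a random distribution $P'=(1-\tau)P+\tau G$ with $\mathbb E\tau\le\varepsilon$, whose law does not depend on $Q$, such that on an i.i.d. sample from $P$,*
$$\big\|\mathbb E M_{\widetilde P}-\mathbb EM_{P'}\big\|_{\rm TV}\le\delta .$$

**Remarks.** For $\alpha\le1$ and $n\alpha^2\ge1$, the sample size is $\widetilde O(\alpha\sqrt n/\varepsilon)$. Taking $\varepsilon=\alpha/2$ gives an $(\alpha,\delta)$-private curator with $\widetilde O(\sqrt n)$ records. The protocol is run once, as a black box, so the simulation also preserves computational efficiency.

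The measure $\widetilde P$ is a weighted empirical measure. Equal weights would fail, because a protocol can detect their granularity through a quadratic statistic. We choose the weights so that this granularity has the same low-order moments as a light contamination of $P$ by a few larger atoms.

### 5.2 Consequences for tests and functionals

**Corollary 3.** *Assign to each $P\in\mathcal P$ an arbitrary set of acceptable answers. Let $\alpha\le1$ and $\varepsilon,\delta\in(0,1/2]$. Suppose that an $\alpha$-private protocol for $n$ users returns an answer acceptable for $P$ with probability at least $p$ whenever it is run on an $\varepsilon$-contamination of $P$. Then an $(\varepsilon,\delta)$-centrally private algorithm with*
$$O\!\left(\frac{1+\alpha\sqrt n}{\varepsilon}\,\log^3\frac{2+\alpha\sqrt n}{\varepsilon\delta}\right)$$
*observations from $P$ returns an acceptable answer with probability at least $p-1/20-\delta$.*

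*Proof.* Apply Theorem 3 with $\varepsilon/20$ in place of $\varepsilon$. By Markov's inequality, $\tau>\varepsilon$ with probability at most $1/20$. ∎

The robustness hypothesis is automatic in many distribution-free problems. Suppose that $\mathcal P$ contains all distributions and that
$$|\ell(P,\theta)-\ell(P',\theta)|\le2\|P-P'\|_{\rm TV}.$$
Then a protocol of accuracy $\varepsilon$ satisfies the hypothesis, with "acceptable" meaning loss at most $3\varepsilon$. This covers agnostic learning, means of vectors in the unit ball of any norm, and the distance from $P$ to any fixed class of distributions. It also covers every other functional, with values in any metric space, that is 1-Lipschitz in total variation.

For each such problem, a lower bound $m$ on the classical or the $(\varepsilon,\delta)$-centrally private sample size gives $1+n\alpha^2\gtrsim\varepsilon^2m^2$, up to logarithms. For instance, estimating the distance to uniformity on $d$ points to a small constant accuracy takes $\Omega(d/\log d)$ raw observations [22]. It follows that $n\alpha^2\gtrsim d^2/\mathrm{polylog}(d)$ under arbitrary interaction, which is essentially the cost of learning the whole distribution.

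The corollary also shows that Theorem 3 is optimal up to logarithms when $\alpha\le1$ and $n\alpha^2\gtrsim\varepsilon^{-2}$. A protocol with $n\alpha^2\asymp d^2/\varepsilon^2$ learns a distribution on $d$ points. Any simulator for it needs of order $d/\varepsilon^2\asymp\alpha\sqrt n/\varepsilon$ observations, even without privacy.

## 6 Comparison to related work

### 6.1 Lower bounds under interaction

Three general methods give dimension-dependent lower bounds for fully interactive protocols. Duchi and Rogers [11] use communication complexity for data with independent coordinates. Barnes, Chen and Özgür [3] bound the trace of the Fisher information and apply the van Trees inequality; see [20] for a recent nonparametric use. Acharya, Canonne, Sun and Tyagi [2] extend Assouad's method to hypercubes of perturbations.

These methods can detect costs beyond the square, for example in sparse problems. Each needs a suitable family inside the model, and to our knowledge none bounds $n_\alpha$ in terms of $n_0$. Additivity of divergences across users, which we also exploit, is a standard consequence of the rectangle property; compare [11, 17].

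### 6.2 General complexity measures

Rohde and Steinberger [21] and Duchi and Ruan [12] describe the private estimation of functionals through moduli of continuity in total variation. Edmonds, Nikolov and Ullman [13] treat non-interactive linear queries through factorization norms. Chen and Rakhlin [9] give upper and lower bounds for general sequential problems through a decision-estimation coefficient, with a gap governed by the log-cardinality of the model.

Kasiviswanathan et al. [19] relate local protocols to statistical queries. Joseph, Mao and Roth [18] show that this relation fails exponentially under full interaction. Our theorems therefore cannot be obtained by a general reduction to sequential protocols.

### 6.3 Subsampling, moment matching and central privacy

The closest antecedent of inequality (3) is due to Blanc [6], in adaptive data analysis. He bounds the divergence between a finite-valued query answered from a sample and the same query predicted from a subsample. He deduces a quadratic saving in sample size for adaptive queries, of the kind obtained through privacy in [4].

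Inequality (3) is a counterpart of his bound for private users who may speak any number of times. His setting gives a communication version of Theorem 2. Suppose each user speaks once and sends one of $k$ symbols. Predict each message by the add-one estimator, whose Kullback–Leibler risk is at most $(k-1)/(m+1)$. By the chain rule this predictor satisfies (3) with $N=n(k-1)$, and the proof of Theorem 2 uses nothing else about the protocol.

Moment matching is the classical tool for lower bounds on functionals and tolerant tests [22, 23, 8]. Issartel [16] recently carried it over to non-interactive local privacy, for additive functionals of discrete distributions. Theorem 3 uses it to build an algorithm, on any sample space and under full interaction.

Amplification by shuffling [14] also converts local protocols into central ones. It improves the privacy parameter while keeping all $n$ observations, whereas Theorem 3 reduces the number of observations. The concentration behind part (a) is akin to the square-root group privacy of Bun, Nelson and Stemmer [7], who also proved the non-interactive precursor of Lemma 1.

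## 7 Proof of Theorem 1 and related results

### 7.1 Proof of Theorem 1

Let $\kappa=e^\alpha-1$ and $\sigma=\sinh^2(\alpha/2)=\kappa^2/(4e^\alpha)$. We first show that every measurable $f:\mathcal X\to[1,e^\alpha]$ satisfies
$$\log Pf-\mathbb E\log\widehat P_mf\le\frac\sigma m. \tag{7}$$

Write $f=1+\kappa h$ with $0\le h\le1$, and set $p=Ph$ and $\hat p=\widehat P_mh$. If $p\in\{0,1\}$, then $\hat p=p$ almost surely and there is nothing to prove. Otherwise we use a convexity device familiar from Bernstein polynomials.

For $t\in(0,1)$,
$$(1+\kappa t)^2=\big((1-t)+e^\alpha t\big)^2\ge4e^\alpha t(1-t).$$
The function $t\mapsto\log(1+\kappa t)+\sigma\,\mathrm{kl}(t\|p)$ therefore has second derivative
$$-\frac{\kappa^2}{(1+\kappa t)^2}+\frac{\sigma}{t(1-t)}\ge0,$$
so it is convex on $[0,1]$. Since $\mathbb E\hat p=p$, Jensen's inequality gives
$$\log(1+\kappa p)-\mathbb E\log(1+\kappa\hat p)\le\sigma\,\mathbb E\,\mathrm{kl}(\hat p\|p)\le\sigma\,\frac{\mathbb E(\hat p-p)^2}{p(1-p)}\le\frac\sigma m .$$
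The last step uses $\operatorname{Var}_P(h)\le p(1-p)$. This proves (7).

By (2),
$$D(M_P\|M_{\widehat P_m})=\sum_{i=1}^n\int\Big(\log Pf_i(z,\cdot)-\log\widehat P_mf_i(z,\cdot)\Big)\,M_P(dz).$$
The integrands are bounded, and $M_P$ does not depend on the sample. We may therefore take the expectation inside and apply (7) for each $i$ and $z$. This gives (3).

For (4), let $S$ be a sample of size $m$ from $P_V$, independent of $Z$ given $V$, with empirical measure $\widehat P_m$. Then
$$I(V;Z)\le I(V;S)+I(V;Z\mid S).$$
Among all kernels $K$, the conditional law of $Z$ given $S$ minimizes $\mathbb E\,D(M_{P_V}\|K(\cdot\mid S))$, and the minimum is $I(V;Z\mid S)$. Taking $K=M_{\widehat P_m}$ and applying (3) conditionally on $V$ gives $I(V;Z\mid S)\le N/m$.

Finally, conditional independence gives $I(V;S)\le mI_1$. The choice $m=\lceil\sqrt{N/I_1}\rceil$ proves (5) when $0<I_1<\infty$. The remaining cases are immediate. ∎

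### 7.2 Proof of Corollary 1

We have $I_1\le\rho$. Fano's inequality and (5) give
$$\tfrac23d-\log2\le2\sqrt{N\rho}+\rho .$$
By the assumption on $d$, it follows that $2\sqrt{N\rho}\ge d/3$. ∎

## 8 Proof of Theorem 2 and related results

### 8.1 Proof of Theorem 2

We may assume that $n=n_\alpha(\varepsilon)$ is finite and positive. Fix a protocol and an estimator that achieve accuracy $\varepsilon$, and write $N=N(\varepsilon)$. Set
$$m=\lceil\sqrt{vN}\rceil,\qquad h=15\Big(\frac Nm+\log2\Big),\qquad L=\lceil3e^h\rceil .$$
The classical estimator has three steps.

1. Draw $m$ observations and form $\widehat P_m$.
2. Independently $L$ times, draw $n$ points from $\widehat P_m$, run the protocol on them and record the answer.
3. Validate the $L$ answers on $\lceil v\log L\rceil$ fresh observations.

Fix $P\in\mathcal P$, and let $A$ be the set of transcripts whose answer has loss at most $\varepsilon$ at $P$. Then $M_P(A)\ge2/3$. By data processing and the bound $\mathrm{kl}(p\|q)\ge p\log(1/q)-\log2$,
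$$D(M_P\|M_{\widehat P_m})\ge\frac23\log\frac1{M_{\widehat P_m}(A)}-\log2 .$$
Together with (3), this gives $\mathbb E\log(1/M_{\widehat P_m}(A))\le h/10$.

By Markov's inequality, $M_{\widehat P_m}(A)\ge e^{-h}$ with probability at least $9/10$. On that event, all $L$ runs miss $A$ with probability at most $e^{-3}<1/20$. Validation fails with probability at most $1/10$. The total probability of failure is at most $1/4$.

Since $\log L\le15N/m+12$, the number of observations used is at most
$$m+v(15N/m+12)+1\le16\sqrt{vN}+14v .$$
If $n_0(\varepsilon')\ge28v$, this gives $N\ge n_0(\varepsilon')^2/(1024v)$. Inequality (6) now follows from Lemma 2. ∎

The same proof works, with other constants, for a protocol that succeeds with any fixed positive probability.

### 8.2 Proof of Lemma 2

For (a), choose the candidate of smallest empirical risk. By Hoeffding's inequality, $C\varepsilon^{-2}\log L$ observations estimate all $L$ risks to within $\varepsilon/2$ with probability at least $9/10$. The chosen candidate then has excess risk at most $2\varepsilon$.

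For (b), we use the minimum distance rule of Yatracos [25]. For each pair of candidates choose $f_{kl}\in\mathcal F$ with
$$|\theta_k(f_{kl})-\theta_l(f_{kl})|\ge\sup_{f\in\mathcal F}|\theta_k(f)-\theta_l(f)|-\varepsilon/2 .$$
With $C\varepsilon^{-2}\log L$ observations, the empirical means of these functions are all within $\varepsilon/4$ of their expectations with probability at least $9/10$. Select the candidate whose largest discrepancy from these empirical means is least.

A candidate $\theta^*$ of loss at most $\varepsilon$ has discrepancy at most $5\varepsilon/4$, and hence so does the selected candidate. The two differ by at most $5\varepsilon/2+\varepsilon/2$ on all of $\mathcal F$. The selected candidate thus has loss at most $4\varepsilon$.

For (c) and (d) we use known hold-out bounds, from Birgé [5] and from Györfi et al. [15, Theorem 7.1] respectively. Given $L\ge2$ candidates and $k$ observations, each provides a selection $\hat\theta$ with
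$$\mathbb E\,\ell(P,\hat\theta)^2\le C\Big(\min_l\ell(P,\theta_l)^2+\frac{\log L}k\Big).$$
In (d) the candidates are first clipped to $[0,1]$. Take $k\ge\varepsilon^{-2}\log L$ and apply Markov's inequality. ∎

### 8.3 Proof of Proposition 1

Take $d=\lceil(2A/\varepsilon)^{1/s}\rceil$, so that the approximation error is at most $\varepsilon/2$. By John's theorem, $E_d$ has a Euclidean norm with $\|y\|_1\le\|y\|_2\le\sqrt d\,\|y\|_1$. The vectors $t_d(x)$ lie in the Euclidean ball of radius $r=A\sqrt d$.

Proposition 3 of [10] gives a non-interactive protocol that estimates the mean of any distribution on such a ball with mean squared error at most $Cr^2d/(n\alpha^2)$. Hence $n\alpha^2\ge CA^2d^2/\varepsilon^2$ suffices to estimate $\mathbb E_Pt_d(X)$ within $\varepsilon/2$ with probability $2/3$. This proves $\alpha^2n_\alpha(\varepsilon)\lesssim\varepsilon^{-2-2/s}$.

Theorem 2 now gives $n_0(\varepsilon)\lesssim\varepsilon^{-2-1/s}$. With the assumed lower bound on $n_0$, inequality (6) gives the matching lower bound on $n_\alpha$. ∎

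## 9 Proof of Theorem 3

We show that the law of the transcript depends analytically on the mass of any single atom, in a disc of radius of order $1/\Gamma$. The population $P$ behaves like a collection of atoms of size zero. We extrapolate to size zero from atoms of positive size, using a formula whose negative coefficients have small total weight. The positive coefficients define the simulator, and the negative ones define the contamination.

Throughout, $\kappa=e^\alpha-1$, so that $\kappa/\Gamma\le1/2$ and $n\kappa^2/\Gamma^2\le1/4$. For a sufficiently large universal constant $C_0$, set
$$R=\Big\lceil C_0\log\frac\Gamma{\varepsilon\delta}\Big\rceil,\qquad b=\frac1{64\Gamma R},\qquad a=\frac{\varepsilon b}{8R^2}=\frac{\varepsilon}{512\Gamma R^3},\qquad m=\Big\lceil\frac5a\Big\rceil .$$
This $m$ satisfies the bound in the theorem.

### 9.1 The effect of one atom

Fix a distribution $H$ and a point $x$, and define
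$$g_i(z)=\frac{f_i(z,x)}{Hf_i(z,\cdot)}-1,\qquad D_s(z)=\prod_{i=1}^n\big(1+sg_i(z)\big),\qquad Y_x(z)=\sum_{i=1}^ng_i(z).$$
Then $|g_i|\le\kappa$. By (2), for $s\in[0,1]$ the function $D_s$ is the density of $M_{(1-s)H+s\mathbf e_x}$ with respect to $M_H$. The integral $\int D_s\,dM_H$ is a polynomial in $s$ that equals one on $[0,1]$. It therefore equals one for every $s$.

**Lemma 3.** *For every complex $s$ with $|s|\le1/\Gamma$, we have $\int|D_s|\,dM_H\le2$. Moreover, $\int e^{|Y_x|/\Gamma}dM_H\le3$.*

*Proof.* Let $s_0$ and $s_1$ be the real and imaginary parts of $s$. Since $1+s_0g_i\ge1/2$,
$$|1+sg_i|^2=(1+s_0g_i)^2+s_1^2g_i^2\le(1+s_0g_i)^2(1+4s_1^2\kappa^2).$$
Hence $|D_s|\le D_{s_0}e^{2n\kappa^2s_1^2}\le e^{1/2}D_{s_0}$. Integrating proves the first claim.

For $|y|\le1/2$ we have $e^y\le(1+y)e^{y^2}$. Thus $e^{\pm Y_x/\Gamma}\le e^{1/4}D_{\pm1/\Gamma}$, and the second integral is at most $2e^{1/4}<3$. ∎

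### 9.2 An almost positive extrapolation formula

**Lemma 4.** *There are nodes $a=u_0<\dots<u_R=b$ and nonzero reals $w_0,\dots,w_R$ such that*
$$\sum_jw_jq(u_j)=q(0)\quad\text{for every polynomial } q \text{ of degree at most } R, \tag{8}$$
*and such that $w_0\ge1$ and $\sum_j|w_j|\le1+\varepsilon$.*

*Proof.* Let $y(u)=(a+b-2u)/(b-a)$, and define $u_j$ by $y(u_j)=\cos(j\pi/R)$. Take the Lagrange weights
$$w_j=\prod_{k\ne j}\frac{u_k}{u_k-u_j}.$$
They satisfy (8), the sign of $w_j$ is $(-1)^j$, and $w_0\ge1$.

The Chebyshev polynomial $T_R$ satisfies $T_R(y(u_j))=(-1)^j$. Applying (8) to $T_R\circ y$ gives $\sum_j|w_j|=T_R(y(0))$.

If $1+t=\cosh\xi$, then $\xi^2\le2t$, and so $T_R(1+t)=\cosh(R\xi)\le e^{R^2t}$. Since $1\le y(0)\le1+4a/b=1+\varepsilon/(2R^2)$, we obtain $\sum_j|w_j|\le e^{\varepsilon/2}\le1+\varepsilon$. ∎

Let $\eta=\sum_{w_j<0}|w_j|$. By (8), $\sum_jw_j=1$. The positive weights therefore sum to $1+\eta$, and $\eta\le\varepsilon/2$.

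### 9.3 The simulator and an interpolation

Let $\Lambda=\sum_{w_j>0}w_j/u_j$. Lemma 4 gives $1/a\le\Lambda\le2/a$. Independently of the data, draw $K\sim\mathrm{Poisson}(\Lambda)$ and i.i.d. weights $U_1,U_2,\dots$ with
$$\mathbb P(U=u_j)=\frac{w_j}{u_j\Lambda}\qquad(w_j>0).$$
Fix any point $x_0\in\mathcal X$. The simulator uses
$$B=a\,\mathbf e_{x_0}+\sum_{l=1}^{\min(K,m)}U_l\,\mathbf e_{x_l},\qquad\widetilde P=\frac B{|B|}.$$
We record that
$$\mathbb EU=\frac{1+\eta}\Lambda\le2a,\qquad\mathbb P(K>m)\le e^{(e-1)\Lambda-m}\le e^{-1/a}\le e^{-R}. \tag{9}$$

Now fix $P$. For $t\in[0,1]$, let $K_0(t),\dots,K_R(t)$ be independent Poisson variables with means
$$\lambda_j(t)=\begin{cases}(1-t)\,w_j/u_j,&w_j>0,\\[2pt] t\,|w_j|/u_j,&w_j<0.\end{cases}$$
In both cases $\lambda_j'(t)=-w_j/u_j$. With independent draws $X_{j,l}\sim P$, put
$$B_t=a\,\mathbf e_{x_0}+tP+\sum_{j=0}^Ru_j\sum_{l=1}^{K_j(t)}\mathbf e_{X_{j,l}}.$$

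By Poisson splitting, $B_0$ has the law of $B$ on an i.i.d. sample, with the cap $m$ removed.

At the other end, $B_1$ is $P$ plus a nonnegative measure. Thus $P'=B_1/|B_1|$ has the form $(1-\tau)P+\tau G$ with $\tau=1-1/|B_1|\le|B_1|-1$. It follows that $\mathbb E\tau\le a+\eta\le\varepsilon$. This is the distribution $P'$ of the theorem.

The total mass is unlikely to be small anywhere along the path. We have $\mathbb E|B_t|=a+1+\eta\ge1$ and $\sum_j\lambda_j(t)u_j^2\le2b$. For $\xi>0$,
$$\log\mathbb E\,e^{-\xi(|B_t|-\mathbb E|B_t|)}=\sum_j\lambda_j(t)\big(e^{-\xi u_j}-1+\xi u_j\big)\le\xi^2b .$$
Taking $\xi=1/(8b)$ gives
$$\mathbb P(|B_t|<3/4)\le e^{-1/(64b)}=e^{-\Gamma R}\le e^{-4R}. \tag{10}$$

### 9.4 Accuracy: proof of part (b)

Fix a set $A$ of transcripts. For a finite measure $B$ with $|B|\ge a$, write $H=B/|B|$ and $F(B)=M_H(A)$. For a point $x$, let $\varphi(s)=\int_AD_s\,dM_H$, with $D_s$ as in Section 9.1. Then for $u\ge0$,
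$$F(B+u\,\mathbf e_x)=\varphi\Big(\frac u{|B|+u}\Big).$$
Define
$$\psi_{B,x}(u)=\frac{F(B+u\,\mathbf e_x)-F(B)}u,$$
extended analytically to complex $u$ with $|u|<|B|$. Its value at zero is
$$\psi_{B,x}(0)=\frac{\varphi'(0)}{|B|}=\frac1{|B|}\int_AY_x\,dM_H .$$
Lemma 3 and Cauchy's estimate give $|\varphi'(0)|\le2\Gamma$, so $|\psi_{B,x}(0)|\le2\Gamma/a$.

Differentiating (2) in the direction of $P$ gives
$$\frac d{dh}F(B+hP)\Big|_{h=0}=\frac1{|B|}\int_A\sum_{i=1}^n\Big(\frac{Pf_i(z,\cdot)}{Hf_i(z,\cdot)}-1\Big)M_H(dz)=\int\psi_{B,x}(0)\,P(dx). \tag{11}$$

Let $\Phi(t)=\mathbb EF(B_t)$, and expand it as a series over the values of the Poisson counts. Both $F$ and the derivative (11) are uniformly bounded. So $\Phi$ is continuous on $[0,1]$, and the series may be differentiated term by term on $(0,1)$.

For a bounded function $h$ of a Poisson variable $J$ with mean $\lambda$, we have $\frac d{d\lambda}\mathbb Eh(J)=\mathbb E[h(J+1)-h(J)]$. Combining this identity with $\lambda_j'=-w_j/u_j$ and (11) gives
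$$\Phi'(t)=\mathbb E\Big[\psi_{B_t,X}(0)-\sum_{j=0}^Rw_j\,\psi_{B_t,X}(u_j)\Big], \tag{12}$$
where $X\sim P$ is independent of $B_t$. The bracket is the error of the extrapolation formula (8). We bound it in two cases.

*Case 1: $|B_t|\ge1/2$.* Let $r=1/(4\Gamma)\le1/16$. For complex $|u|\le r$ we have $|u/(|B_t|+u)|\le1/\Gamma$. By Lemma 3, $|\psi_{B_t,X}|\le3/r=12\Gamma$ on the circle $|u|=r$. The $k$th Taylor coefficient of $\psi_{B_t,X}$ therefore has modulus at most $12\Gamma r^{-k}$.

Since $b\le r/2$, the Taylor polynomial of degree $R$ approximates $\psi_{B_t,X}$ on $[0,b]$ to within $12\Gamma2^{-R}$, and it is exact at zero. By (8) and $\sum_j|w_j|\le2$, the bracket in (12) has modulus at most $24\Gamma2^{-R}$.

*Case 2: $|B_t|<1/2$.* Since $0\le F\le1$ and $u_j\ge a$, we have $|\psi_{B_t,X}(u_j)|\le1/a$. The bracket has modulus at most $2\Gamma/a+2/a\le3\Gamma/a$. By (10), this case has probability at most $e^{-4R}$.

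Integrating (12), and using (9) to restore the cap, we obtain
$$\big|\mathbb EM_{\widetilde P}(A)-\mathbb EM_{P'}(A)\big|\le24\Gamma2^{-R}+\frac{1536\,\Gamma^2R^3}\varepsilon\,e^{-4R}+e^{-R}.$$
For $C_0$ large enough the right side is at most $\delta$. Since $A$ was arbitrary, part (b) follows.

### 9.5 Privacy: proof of part (a)

Take two samples that differ only at position $l$, where they have values $x$ and $x'$. Condition on $K$ and on all weights other than $U_l$. If $l>K$, the two output laws coincide.

Otherwise, let $B'$ be $B$ with its $l$th term removed. This measure is the same for both samples. The total mass does not depend on the data, and $U_l\le b\le1/4$. So by (9) and (10), the event that $l\le K$ and $|B'|<1/2$ has probability at most $e^{-R}+e^{-4R}$.

Suppose that $l\le K$ and $|B'|\ge1/2$, and let $H=B'/|B'|$. On the sample containing $x$, the conditional output law has density $\mathbb E_UD_{s(U)}$ with respect to $M_H$, where
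$$s(U)=\frac U{|B'|+U}\le2U\le\frac1{32\Gamma R}.$$
The same holds for $x'$. Let
$$T=\{z:\ |Y_x(z)|\le\Gamma R,\ |Y_{x'}(z)|\le\Gamma R\}.$$
By Lemma 3 and Markov's inequality, $M_H(T^c)\le6e^{-R}$.

On $T$, the inequality $|\log(1+y)-y|\le y^2$ for $|y|\le1/2$ gives, with $s=s(U)$,
$$|\log D_s|\le s\Gamma R+s^2n\kappa^2\le2s\Gamma R\le\tfrac1{16}.$$
Hence $|D_s-1|\le4s\Gamma R\le8U\Gamma R$. Averaging over $U$ and using (9), both output densities lie within $16a\Gamma R\le\varepsilon/32$ of one on $T$. Their ratio there is at most $e^\varepsilon$.

Off $T$, we use $D_s\le e^{sY_x}\le e^{|Y_x|/(2\Gamma)}$, and likewise for $x'$. By Cauchy–Schwarz and Lemma 3, either output law gives $T^c$ mass at most $(3\cdot6e^{-R})^{1/2}\le5e^{-R/2}$.

Averaging over the conditioning shows that the algorithm is $(\varepsilon,\delta')$-private with
$$\delta'=5e^{-R/2}+e^{-R}+e^{-4R}.$$
For $C_0$ large enough, $\delta'\le\delta$. This completes the proof of Theorem 3. ∎

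## 10 Conclusions

The dimension penalty and the slower nonparametric rates found in [10] are instances of a general law. For learning problems and for robust problems, $n$ locally private users can be replaced by about $\alpha\sqrt n/\varepsilon$ raw observations, whatever the model and however the users interact. For robust problems, the replacement is itself centrally private.

Several questions remain. We have not determined the best logarithmic factor in Theorem 3, or its sharp form for large $\alpha$. The reduction in Theorem 2 runs the protocol exponentially many times, and it would be useful to know when it can be made efficient. It is also open to describe exactly those models for which the cost of privacy is no more than the square.

## Appendix A. Proof of Lemma 1

View the protocol as a tree of partial transcripts, and treat the public coins as moves of a party with no data. A strategy for user $i$ with observation $x$ is described by numbers $q_i(z,x)\ge0$, equal to one at the root. They satisfy $q_i(z,x)=\sum_yq_i(zy,x)$ at nodes where $i$ speaks, and they are unchanged by the moves of others. Conversely, any such numbers define a strategy.

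Fix $i$, $x$ and a reference point $x_0$, and write $q=q_i(\cdot,x)$ and $q_0=q_i(\cdot,x_0)$. Let $J(z)=[e^{-\alpha}q_0(z),\,e^\alpha q_0(z)]$, and define
$$\Delta_+=(q-e^\alpha q_0)_+,\qquad \Delta_-=(e^{-\alpha}q_0-q)_+,\qquad \Delta=\Delta_++\Delta_-,\qquad c=q-\Delta_++\Delta_- .$$
Thus $c(z)$ is the point of $J(z)$ nearest to $q(z)$.

We construct a strategy $q'$ with $q'(z)\in J(z)$, starting from $q'=1$ at the root. At a node where $i$ speaks, the endpoints of the intervals $J(zy)$ sum to those of $J(z)$. We can therefore move all the numbers $c(zy)$ in the same direction, each by the same fraction of the room in its interval, until they sum to $q'(z)$. Call the results $q'(zy)$. Then
$$\sum_y|q'(zy)-c(zy)|=\Big|q'(z)-\sum_yc(zy)\Big|\le|q'(z)-c(z)|+\sum_y\Delta(zy)-\Delta(z),$$
where we used $\sum_y\Delta_\pm(zy)\ge\Delta_\pm(z)$.

Fix the other users' observations. Let $r(z)$ be the product of their original factors and the factor of the public coins. The quantity $|q'-c|-\Delta$ vanishes at the root. By the last display and induction on the depth, its $r$-weighted sum over complete transcripts is at most zero. Therefore
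$$\sum_zr\,|q'-q|\le2\sum_zr\,\Delta\le4\delta ,$$
because $(\alpha,\delta)$-privacy bounds each of $\sum_zr\Delta_+$ and $\sum_zr\Delta_-$ by $\delta$. Changing the strategy of user $i$ alone thus moves the transcript by at most $2\delta$ in total variation.

Now change every user's strategy. With expectations under the original protocol, the total variation distance is
$$\mathbb E\Big(1-\prod_i\frac{q_i'}{q_i}\Big)_+\le\sum_i\mathbb E\Big(1-\frac{q_i'}{q_i}\Big)_+\le2n\delta .$$
Each $q_i'(z,\cdot)$ takes values in $J(z)$, so the new protocol is $2\alpha$-private. ∎

## References

[1] J. Acharya, C. L. Canonne, Z. Sun and H. Tyagi. The role of interactivity in structured estimation. *COLT*, 2022. arXiv:2203.06870.

[2] J. Acharya, C. L. Canonne, Z. Sun and H. Tyagi. Unified lower bounds for interactive high-dimensional estimation under information constraints. *NeurIPS*, 2023. arXiv:2010.06562.

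[3] L. P. Barnes, W.-N. Chen and A. Özgür. Fisher information under local differential privacy. *IEEE Journal on Selected Areas in Information Theory*, 2020.

[4] R. Bassily, K. Nissim, A. Smith, T. Steinke, U. Stemmer and J. Ullman. Algorithmic stability for adaptive data analysis. *STOC*, 2016.

[5] L. Birgé. Model selection via testing: an alternative to (penalized) maximum likelihood estimators. *Annales de l'IHP Probabilités et Statistiques*, 2006.

[6] G. Blanc. Subsampling suffices for adaptive data analysis. *STOC*, 2023. arXiv:2302.08661.

[7] M. Bun, J. Nelson and U. Stemmer. Heavy hitters and the structure of local privacy. *PODS*, 2018.

[8] C. L. Canonne, A. Jain, G. Kamath and J. Li. The price of tolerance in distribution testing. *COLT*, 2022. arXiv:2106.13414.

[9] F. Chen and A. Rakhlin. Decision making in changing environments: robustness, query-based learning, and differential privacy. arXiv:2501.14928, 2025.

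[10] J. C. Duchi, M. I. Jordan and M. J. Wainwright. Local privacy, data processing inequalities, and minimax rates. arXiv:1302.3203, 2013.

[11] J. Duchi and R. Rogers. Lower bounds for locally private estimation via communication complexity. *COLT*, 2019. arXiv:1902.00582.

[12] J. C. Duchi and F. Ruan. The right complexity measure in locally private estimation: it is not the Fisher information. *Annals of Statistics*, 2024.

[13] A. Edmonds, A. Nikolov and J. Ullman. The power of factorization mechanisms in local and central differential privacy. *STOC*, 2020.

[14] Ú. Erlingsson, V. Feldman, I. Mironov, A. Raghunathan, K. Talwar and A. Thakurta. Amplification by shuffling: from local to central differential privacy via anonymity. *SODA*, 2019.

[15] L. Györfi, M. Kohler, A. Krzyżak and H. Walk. *A Distribution-Free Theory of Nonparametric Regression*. Springer, 2002.

[16] Y. Issartel. Functional estimation under local differential privacy: general lower bounds and applications to entropy and power sums. arXiv:2611.25063, 2026.

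[17] M. Joseph, J. Mao, S. Neel and A. Roth. The role of interactivity in local differential privacy. *FOCS*, 2019.

[18] M. Joseph, J. Mao and A. Roth. Exponential separations in local differential privacy. *SODA*, 2020. arXiv:1907.00813.

[19] S. P. Kasiviswanathan, H. K. Lee, K. Nissim, S. Raskhodnikova and A. Smith. What can we learn privately? *SIAM Journal on Computing*, 2011.

[20] Y. Liu, X. Chang and Q. Hu. Sharp critical rates for locally private distribution estimation. arXiv:2611.01289, 2026.

[21] A. Rohde and L. Steinberger. Geometrizing rates of convergence under local differential privacy constraints. *Annals of Statistics*, 2020.

[22] G. Valiant and P. Valiant. The power of linear estimators. *FOCS*, 2011.

[23] Y. Wu and P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. *IEEE Transactions on Information Theory*, 2016.

[24] Y. Yang and A. Barron. Information-theoretic determination of minimax rates of convergence. *Annals of Statistics*, 1999.

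[25] Y. G. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. *Annals of Statistics*, 1985.

[26] M. Ye and A. Barg. Optimal schemes for discrete distribution estimation under locally differential privacy. *IEEE Transactions on Information Theory*, 2018.
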